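\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\boK}{\mathcal{K}}
\newcommand{\boL}{\mathcal{L}}
\newcommand{\boN}{\mathcal{N}}
\newcommand{\boP}{\mathcal{P}}
\newcommand{\boQ}{\mathcal{Q}}
\newcommand{\boV}{\mathcal{V}}
\newcommand{\boX}{\mathcal{X}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\fp}{\mathop{\rm f.p.}}
\renewcommand{\Re}{\mathop{\rm Re}}
\renewcommand{\Im}{\mathop{\rm Im}}
\DeclareMathOperator{\artanh}{artanh}

\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{step}{Step}
\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem*{remarks}{Remarks}

\begin{document}

\title{Stability and instability for solitary waves of the Serre-Green-Naghdi equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
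\maketitle

\begin{abstract}
The Serre-Green-Naghdi equations have an explicit solitary wave for each speed $c>1$. Li proved in 2001 that it is spectrally stable when $c$ is close to $1$, and the question whether stability holds for all speeds has remained open. We answer it in the negative: all sufficiently fast waves are spectrally and orbitally unstable, and the number of their unstable eigenvalues tends to infinity with $c$. On the other hand, we prove linear asymptotic stability for $1<c\leq\sqrt2$, that is for all amplitudes up to the depth of the fluid. Both results follow from virial identities for a dual problem, in the spirit of the one found by B\'ethuel, Gravejat and Smets for the Gross-Pitaevskii equation.
\end{abstract}

\section{Introduction}

We study the Serre-Green-Naghdi equations
\begin{equation}
\label{SGN}\tag{SGN}
\left\{\begin{aligned}
&\partial_t h+\partial_x(hu)=0,\\
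&\partial_t u+u\,\partial_x u+\partial_x h=\frac1{3h}\partial_x\Big(h^3\big(\partial_{xt}u+u\,\partial_{xx}u-(\partial_xu)^2\big)\Big),
\end{aligned}\right.
\end{equation}
for real functions $h>0$ and $u$ on $\R\times\R$, with $(h,u)\to(1,0)$ as $|x|\to+\infty$. They describe the depth $h$ and the mean horizontal velocity $u$ of a layer of water over a flat bottom \cite{Serre,SuGa,GrNa}. Their derivation assumes that the waves are long, but not that they are small, and for this reason they are a basic model in coastal oceanography (see \cite{Lannes}). The system is Hamiltonian, with energy
$$E(h,u):=\frac12\int_\R\Big((h-1)^2+hu^2+\frac{h^3}3(\partial_xu)^2\Big).$$
For each speed $c>1$, it has a solitary wave $U_c(x-ct)$, whose profile $U_c=(h_c,u_c)$ is
\begin{equation}
\label{eq:wave}
h_c(x):=1+\frac{c^2-1}{\cosh^2\big(\frac{\sqrt3}2kx\big)},\qquad u_c:=c\Big(1-\frac1{h_c}\Big),\qquad\text{with}\quad\eps:=\frac1{c^2},\quad k:=\sqrt{1-\eps}.
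\end{equation}
A direct integration gives
\begin{equation}
\label{eq:dE}
E(U_c)=\frac{4c^4}{\sqrt3}\int_0^k\frac{k^2-T^2}{1-T^2}\,dT,\qquad\text{so that}\qquad\frac d{dc}E(U_c)>0.
\end{equation}

This paper is concerned with the stability of these waves. They travel faster than the two families of linear waves, and in the moving frame these two families carry energies of opposite signs. As a result, $U_c$ is a critical point of infinite index and co-index of the natural conserved functional \cite{Li2}, and the variational theory of \cite{GSS} does not apply. Even the location of the spectrum is then an issue. We call $\Lambda\in\C$ an eigenvalue of $U_c$ when the linearization of \eqref{SGN} has a non-zero solution $e^{\Lambda t}W(x-ct)$ with $W\in H^\infty(\R)^2$. By comparison with the Korteweg-de Vries equation, Li obtained

\begin{thm}[\cite{Li1}]
\label{thm:Li}
There exists a number $c_0>1$ such that $U_c$ has no eigenvalue with positive real part when $1<c<c_0$.
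\end{thm}

The number $c_0$ is not explicit. To our knowledge, neither stability nor instability has been proved for any wave outside this perturbative regime, although finite amplitudes are the purpose of the model. The simulations in \cite{MID,DuKl} show stable propagation, also for large waves, and by \eqref{eq:dE} the energy has no turning point. It is therefore natural to expect that all the waves are stable. Our first result confirms this expectation at the linear level, up to the amplitude $c^2-1=1$.

\begin{thm}
\label{thm:stable}
Let $1<c\leq\sqrt2$. The only eigenvalue of $U_c$ is $0$.
\end{thm}

We will also show that the linearized flow then decays exponentially in weighted spaces, modulo translations and changes of speed (see Theorem \ref{thm:decay} below). Our main result is that the expectation is false in general. We set $\boX^m:=H^m(\R)\times H^{m+1}(\R)$.

\begin{thm}
\label{thm:unstable}
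There exists a number $c_*$ such that, for any $c\geq c_*$, the wave $U_c$ has an eigenvalue with positive real part, and is orbitally unstable. More precisely, given any integer $m\geq1$, there exist a number $\gamma>0$ and a solution $(h,u)$ to \eqref{SGN}, with $(h-1,u)\in C^0((-\infty,0],\boX^m)$, such that
$$\big\|(h,u)(\cdot,t)-U_c(\cdot-ct)\big\|_{\boX^m}=O(e^{\gamma t})\quad\text{as }t\to-\infty,$$
whereas
$$\inf_{x_0\in\R}\big\|(h,u)(\cdot,0)-U_c(\cdot-x_0)\big\|_{L^2(\R)^2}>0.$$
\end{thm}

\begin{remarks}
$(i)$ Solitary waves of the full water wave problem have speeds less than $\sqrt2$ \cite{Starr,KePr}. Theorem \ref{thm:stable} thus covers every speed at which $U_c$ can represent such a wave.

\noindent$(ii)$ The instability is oscillatory and weak. The eigenvalues that we construct have imaginary parts of order $1/c$, and real parts of order $c^{-3}\log c$ (see Theorem \ref{thm:eigen} below). They cross the imaginary axis when a logarithm of $c$ exceeds a constant, so we expect the threshold to lie far beyond the speeds which have been simulated. Theorem \ref{thm:unstable} is a statement about the equations, and not a prediction about water.

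\noindent$(iii)$ We do not locate the transition between the two regimes, and we make no claim of nonlinear stability for $c\leq\sqrt2$.
\end{remarks}

The use of Evans functions and exponential weights for solitary waves was developed by Pego and Weinstein \cite{PW1,PW2}. For the water wave problem, Pego and Sun \cite{PeSu} proved in this framework the linear asymptotic stability of small waves, while the known instability of steep waves is tied to a turning point of the energy \cite{Tanaka,Lin}. The mechanism in Theorem \ref{thm:unstable} is different, since eigenvalues emerge from the essential spectrum away from the origin. Such a transition was observed numerically for a model of lattice vibrations by Pego, Smereka and Weinstein \cite{PSW}. Instabilities of large periodic waves of \eqref{SGN} were computed in \cite{CaCi}. We refer to \cite{BCM,BCDM} for recent results on asymptotic stability in other bidirectional models.

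Our starting point is the rigidity argument of B\'ethuel, Gravejat and Smets \cite{BGS} for the dark solitons of the Gross-Pitaevskii equation. Following Martel \cite{Martel} and Martel and Merle \cite{MaMe}, they pass to a dual variable, for which the profile itself is a stationary solution. They then build a matrix-valued virial functional from the logarithmic derivative of the profile. Its derivative vanishes on the profile, and it has a sign although waves propagate in both directions. We construct such a functional for \eqref{SGN}. Since no orbital stability is available here, it is not enough to rule out localized solutions: we also have to deal with modes which radiate behind the wave. For this reason we integrate our identities on the half-line ahead of the crest, and we recover the other half by reversibility.

The rest of this introduction describes the steps of the proofs, and derives the theorems from four propositions which are established afterwards.

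\subsection{Lagrangian form of the equations}
\label{sub:lag}

Let $y$ be the mass coordinate, given by $dy=h\,dx-hu\,dt$. We fix $c>1$ and set $\tau:=\sqrt3\,ct$, $s:=-\sqrt3\,y$ and $w:=u/c$. Then \eqref{SGN} becomes
\begin{equation}
\label{LSGN}\tag{LSGN}
\partial_\tau\Big(1-\frac1h\Big)=\partial_sw,\qquad\partial_\tau w=\partial_sp,\qquad p=\frac\eps2h^2+h^2\partial_{\tau\tau}h.
\end{equation}
The pressure $p$ is determined by the elliptic equation $p-h^4\partial_{ss}p=\eps h^2/2+2h^5(\partial_sw)^2$. Hence, for $m\geq1$, \eqref{LSGN} is an ordinary differential equation for $(1-1/h,w)$, with a smooth vector field on an open subset of $\boX^m$.

The solitary wave takes the form $h=H(\xi)$, $w=Z(\xi)$, $p=\eps/2+Z(\xi)$, where $\xi:=s+\tau$ and $Z:=1-1/H$. The function $H$ is even, the crest is at $\xi=0$, and the fluid ahead of the crest corresponds to $\xi<0$. We denote by $T(\xi)$ the odd function $k\tanh(\sqrt3k(x-ct)/2)$, and by a dot the derivative with respect to $\xi$. It follows from \eqref{eq:wave} that
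\begin{equation}
\label{eq:profile}
\dot H=ZT,\qquad\dot T=-\frac\eps2Z,\qquad\rho:=1-T^2=\eps H.
\end{equation}
We also set $n:=H-1$. The linearized equations for a perturbation $(\phi,\psi,q)$ of $(1-1/h,w,p)$ are
\begin{equation}
\label{eq:lin}
\partial_\tau\phi=\partial_s\psi,\qquad\partial_\tau\psi=\partial_sq,\qquad q=\partial_\tau(b\,\partial_\tau\phi)+a\phi,
\end{equation}
with the even coefficients
\begin{equation}
\label{eq:ab}
b:=H^4,\qquad a:=\rho+2n+H^2\frac d{d\xi}(2nT).
\end{equation}
They converge exponentially to $1$ and $\eps$ at infinity. In the variables $(\xi,\tau)$, the generator of \eqref{eq:lin} is
$$\boL_c(\phi,\psi):=\big(\dot\psi-\dot\phi,\ \dot q-\dot\psi\big),\qquad q=(1-b\,\partial_{\xi\xi})^{-1}\big(a\phi+\dot b\,\dot\psi\big).$$

A number $\lambda\neq0$ is an eigenvalue of $\boL_c$ on $\boX^m$ if and only if $\sqrt3\,c\lambda$ is an eigenvalue of $U_c$. Indeed, for such a mode, the rescaled displacement of the particles is $X=(\psi-\phi)/\lambda$, and the Eulerian perturbations of $1-1/h$ and $w$ are $\phi+H\dot ZX$ and $\psi+H\dot ZX$. Their difference is again $\lambda X$, so that this change of unknowns is invertible.

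\subsection{Stability and instability in the Lagrangian framework}

For $\alpha\geq0$, we denote by $\boX^m_\alpha$ the space of the pairs $W$ such that $e^{-\alpha\xi}W\in\boX^m$. The weight penalizes the perturbations located ahead of the wave. The general properties of $\boL_c$ are collected in

\begin{prop}
\label{prop:resolvent}
Let $c>1$ and $m\geq0$. There exists a number $\alpha_c\in(0,k)$ such that, for $0\leq\alpha\leq\alpha_c$, the operator $\boL_c$ generates a strongly continuous group on $\boX^m_\alpha$. If $\delta\geq0$ and $\alpha+\delta>0$, its spectrum in the half-plane $\Re\lambda\geq\delta$ consists of finitely many isolated eigenvalues of finite multiplicity, and its resolvent is uniformly bounded in this half-plane outside a disc. The number $\alpha_c$ and the disc can be chosen locally uniformly in $c$.
\end{prop}

We will combine it with the Gearhart-Pr\"uss theorem \cite{Pruss}: if the generator of a strongly continuous semigroup on a Hilbert space has a uniformly bounded resolvent on the half-plane $\Re\lambda\geq\delta$, then the growth bound of the semigroup is less than $\delta$.

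The following two statements are the precise forms of our linear results.

\begin{thm}
\label{thm:decay}
Let $1<c\leq\sqrt2$, $m\geq0$ and $0<\alpha\leq\alpha_c$. The generalized kernel of $\boL_c$ in $\boX^m_\alpha$ is spanned by the derivatives of the solitary wave with respect to its position and to its speed. If $\boP$ denotes the corresponding spectral projection, there exist two positive numbers $C$ and $\gamma$ such that
$$\big\|e^{\tau\boL_c}(W-\boP W)\big\|_{\boX^m_\alpha}\leq Ce^{-\gamma\tau}\|W\|_{\boX^m_\alpha},$$
for any $W\in\boX^m_\alpha$ and any $\tau\geq0$.
\end{thm}

\begin{thm}
\label{thm:eigen}
Given an integer $j\geq1$, let $\beta_j$ be the solution to $\beta+\arctan\beta=j\pi$. For $c$ large enough, the wave $U_c$ has an eigenvalue $\Lambda_j(c)$ such that
$$\Im\Lambda_j(c)\sim\frac{\sqrt3\,\beta_j}{2c},\qquad\text{and}\qquad\Re\Lambda_j(c)\sim\frac{\sqrt3\,\beta_j^2}{2(2+\beta_j^2)}\,\frac{\log c}{c^3},$$
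as $c\to+\infty$.
\end{thm}

\subsubsection{The dual problem and its reduction to the crest}

The dual variables are the potentials of the two conservation laws in \eqref{eq:lin}, which satisfy
$$\partial_sX=\phi,\qquad\partial_\tau X=\partial_sY=\psi,\qquad\partial_\tau Y=q.$$
We complete them with $\Phi:=Y-b\,\partial_\tau\phi$. We look for solutions of the form $e^{-\lambda s}f(\xi)=e^{\lambda\tau}e^{-\lambda\xi}f(\xi)$, and we keep the same letters for the components of $f=(X,Y,\phi,\Phi)$. This leads to
\begin{equation}
\label{eq:dual}
\dot X=\psi:=\lambda X+\phi,\qquad\dot Y=\lambda Y+\psi,\qquad b\,\dot\phi=Y-\Phi,\qquad\dot\Phi=a\phi.
\end{equation}
For $\lambda=0$, translation invariance provides the solution $X=Y=Z$, $\phi=\dot Z$. In particular, we have $(b\ddot Z)^{\cdot}=(1-a)\dot Z$. At infinity, the exponents $\mu$ of $e^{-\lambda\xi}f$ are the roots of
\begin{equation}
\label{eq:disp}
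(\mu+\lambda)^2(1-\mu^2)=\eps\mu^2.
\end{equation}

\begin{prop}
\label{prop:evans}
Let $c>1$ and $\Re\lambda\geq0$. Equation \eqref{eq:disp} has exactly one root $\mu(\lambda)$ with positive real part, and \eqref{eq:dual} has a unique solution $f_\lambda=O(|e^{(\lambda+\mu(\lambda))\xi}|)$ such that $X\sim Ze^{(\lambda+\mu(\lambda)-k)\xi}$, as $\xi\to-\infty$. For this solution, set
$$D_c(\lambda):=\big[\psi Y-\phi\,\Phi\big](0).$$
The function $D_c$ is analytic near the closed right half-plane, and depends continuously on $c$. Moreover,

$(i)$ it has a zero of order exactly two at $\lambda=0$;

$(ii)$ for $0\leq\alpha\leq\alpha_c$, any eigenvalue $\lambda\neq0$ of $\boL_c$ on $\boX^m_\alpha$ with $\Re\lambda\geq0$ is a zero of $D_c$, and the converse holds when $\alpha+\Re\lambda>0$.
\end{prop}

From now on, the letters $X$, $Y$, $\phi$, $\Phi$ and $\psi$ refer to $f_\lambda$. The Wronskian of $\phi$ with the translation mode satisfies
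\begin{equation}
\label{eq:Pi}
b\big(\dot Z\dot\phi-\ddot Z\phi\big)=\lambda\Pi,\qquad\text{where}\qquad\Pi(\xi):=\int_{-\infty}^\xi\dot Z\,(X+Y),
\end{equation}
since both sides have the same derivative and vanish at $-\infty$.

\subsubsection{A monotonicity formula for moderate speeds}

We write $\langle z,z'\rangle:=\Re(\bar zz')$ for $z,z'\in\C$. The logarithmic derivative of the profile is $\dot Z/Z=T/H^2$. We use it to introduce four quantities which vanish on the translation mode, namely
\begin{equation}
\label{eq:reduced}
G:=Y-X,\quad v:=H^2\psi-TX,\quad\eta:=H^2\phi-TX,\quad\Psi:=\Phi-2nTH^2\phi-\rho\Big(1+\frac n2\Big)X.
\end{equation}
The analogue of the virial identities in \cite{Martel,BGS} is

\begin{lemma}
\label{lem:virial}
Let $c>1$ and $\lambda\in i\R$. The function
$$I:=\frac4{H^2}\Big\langle X,\ T(G-\Psi)+\Big(\frac{n\rho}2-T^2\Big)\eta\Big\rangle+\frac{2T}{H^2}\big(|G|^2-|v|^2\big)$$
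satisfies
$$\dot I=\frac n{H^4}\Big((1+3T^2)\big(2\langle v,\eta\rangle-|G|^2\big)+(1-5T^2)|v|^2\Big).$$
\end{lemma}

The variable $X$ has disappeared from the right-hand side, but this expression has no sign yet. We correct $I$ by means of the quadratic forms
\begin{align*}
N&:=\rho\big(|v|^2-|\eta|^2-|G|^2\big)-|\Psi|^2,\\
K&:=(1+3T^2)\langle G,v\rangle-\frac12\Big((1+3T)|G|^2+\big(\tfrac1{10}-2T+3T^2\big)|v|^2+\big(\tfrac12-5T^2\big)|\Psi|^2+(2+T)|\eta|^2\Big).
\end{align*}
The first one is a conserved flux for the equations at infinity. The coefficients of the second one have no particular meaning, and are chosen for the next two statements to hold.

\begin{prop}
\label{prop:mono}
Let $1<c\leq\sqrt2$ and $\lambda\in i\R$. The function
$$\boV:=I+\frac{2TN+nK}{H^2\rho^3}$$
satisfies
$$\dot\boV\geq\frac n{200\,H^4\rho^3}\big(|G|^2+|\Psi|^2+|v|^2+|\eta|^2\big),$$
for any $\xi\leq0$.
\end{prop}

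This monotonicity formula provides the required rigidity.

\begin{cor}
\label{cor:rigid}
If $1<c\leq\sqrt2$, then $D_c$ does not vanish on $i\R\setminus\{0\}$.
\end{cor}

\begin{proof}
Let $\lambda\in i\R\setminus\{0\}$. The function $\boV$ tends to $0$ at $-\infty$, and $v-\eta=\lambda H^2X$ does not vanish identically. Hence $\boV(0)>0$. At $\xi=0$, we have $T=0$, $\rho=1$ and $0<n\leq1$. At this point, we set
$$A:=\langle G,v\rangle,\qquad B:=\langle\Psi,\eta\rangle,\qquad M:=\langle X,\eta\rangle=\langle X,v\rangle.$$
Then
\begin{equation}
\label{eq:crest}
0<\frac{H^2}n\boV(0)=2M+A-\frac12\Big(|G|^2+\frac{|v|^2}{10}+\frac{|\Psi|^2}2+2|\eta|^2\Big)\leq2M+A-\frac{|A|}5-|B|,
\end{equation}
while
$$H^2\langle\psi,Y\rangle=A+M,\qquad H^2\langle\phi,\Phi\rangle=B+\Big(1+\frac n2\Big)M.$$
Since $\dot\psi=\lambda\psi+(Y-\Phi)/b$, the derivative of $\bar\psi Y-\bar\phi\Phi$ is the real number $|\psi|^2-a|\phi|^2+|Y-\Phi|^2/b$. Therefore $\Im(\bar\psi Y)=\Im(\bar\phi\Phi)$.

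Assume that $D_c(\lambda)=0$. Then $\bar\psi Y$ and $\bar\phi\Phi$ also have the same modulus at the crest, so that their real parts are either opposite, or equal and non-zero. In the first case, we get $M=-2(A+B)/(4+n)$, and
$$2M+A=\frac{nA-4B}{4+n}\leq\frac{|A|}5+|B|.$$
In the second case, we have both $\bar\psi Y=\bar\phi\Phi\neq0$ and $\psi Y=\phi\Phi$, so that $\psi/\phi$ is real. Since $\lambda X=\psi-\phi$, this gives $M=0$, and then $A=B$. Both cases contradict \eqref{eq:crest}.
\end{proof}

\subsubsection{Proofs of Theorems \ref{thm:stable} and \ref{thm:decay} completed}

Let $1<c\leq\sqrt2$. By Proposition \ref{prop:evans} and Corollary \ref{cor:rigid}, the analytic function $D_c(\lambda)/\lambda^2$ has no zero on the imaginary axis. By Propositions \ref{prop:resolvent} and \ref{prop:evans}, applied with $\alpha>0$, its zeros in the right half-plane are bounded, locally uniformly in $c$. The argument principle shows that their number does not depend on $c\in(1,\sqrt2]$, and by Theorem \ref{thm:Li} this number is zero. Hence $U_c$ has no eigenvalue $\Lambda\neq0$ with $\Re\Lambda\geq0$. Theorem \ref{thm:stable} follows from the symmetry $(x,t)\mapsto(-x,-t)$.

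Assume now that $0<\alpha\leq\alpha_c$. We have just seen that $0$ is the only point of the spectrum of $\boL_c$ in the closed right half-plane. An element of the kernel satisfies $\phi=\psi=q$, and then $(b\dot\phi)^\cdot=(1-a)\phi$. Since it decays at $-\infty$, it is proportional to $W_0:=(\dot Z,\dot Z)$. The derivative $W_1$ of the wave with respect to its speed is mapped by $\boL_c$ to a non-zero multiple of $W_0$. The differential of the energy at the wave is continuous on $\boX^m_\alpha$, because $\alpha<k$, and it is conserved by the linearized flow. It therefore vanishes on the range of $\boL_c$, whereas it does not vanish on $W_1$ by \eqref{eq:dE}. The generalized kernel is thus spanned by $W_0$ and $W_1$. The restriction of $\boL_c$ to the kernel of $\boP$ has a uniformly bounded resolvent for $\Re\lambda\geq0$, and the Gearhart-Pr\"uss theorem gives Theorem \ref{thm:decay}. \qed

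\subsubsection{A singular virial identity for large speeds}

For large speeds, we factor out the translation mode completely. On the half-line $\xi<0$, we set $\sigma:=\phi/\dot Z$. Since $b\dot Z^2=Z^2T^2$, equations \eqref{eq:dual} and \eqref{eq:Pi} give
\begin{equation}
\label{eq:sigma}
\dot\sigma=\frac{\lambda\Pi}{Z^2T^2},\qquad\dot\Pi=\dot Z(X+Y),\qquad\dot X=\lambda X+\dot Z\sigma,\qquad\dot Y=\lambda(X+Y)+\dot Z\sigma.
\end{equation}
The function $\sigma$ has a pole at the crest. When a function $g$ expands as $g_{-1}/T+g_*+o(1)$ for $\xi\to0^-$, we call $g_*$ its finite part, and we use the symbol $\fp$ for the finite part of an integral. Since $\dot Z$ and $T$ are odd, we have
$$\sigma_*=\frac{\dot\phi(0)}{\ddot Z(0)},\qquad\Pi=\Pi_*+O(T^2),\qquad\lambda\Pi_*=-\big[b\ddot Z\phi\big](0).$$
As $\psi Y-\phi\Phi=\lambda XY+b\phi\dot\phi$, we obtain
\begin{equation}
\label{eq:Dstar}
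D_c(\lambda)=\lambda\big(X_*Y_*-\sigma_*\Pi_*\big).
\end{equation}
We are led to compare the two products, and we set
$$R_\eps(\zeta):=\frac{X_*Y_*}{\sigma_*\Pi_*},\qquad\text{for}\quad\lambda=\frac{\eps\zeta}2.$$
For $\lambda=i\omega\in i\R$, their moduli are related by the identity
\begin{equation}
\label{eq:singular}
\frac d{d\xi}\big(\bar XY-\bar\sigma\Pi\big)=i\omega\Big(|X|^2+\frac{|\Pi|^2}{Z^2T^2}\Big)-2i\dot Z\,\Im(\bar\sigma X),
\end{equation}
which follows at once from \eqref{eq:sigma}. For large $c$, the last term is negligible and we are left with a sum of two squares. However, the second square is not integrable, and the finite part of its integral is negative. It cancels the contribution of the first square at leading order, and exceeds it at the next order. This is the content of

\begin{prop}
\label{prop:large}
Given a compact subset of $\C\setminus\{1\}$, the function $R_\eps$ is analytic near this set for $\eps$ small enough, and converges uniformly on it to
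$$R_0(\zeta):=\frac{1+\zeta}{1-\zeta}\,e^{2\zeta},$$
as $\eps\to0$. Moreover, we have
\begin{equation}
\label{eq:modulus}
\log|R_\eps(i\beta)|=-\frac{\beta^2}{1+\beta^2}\,\eps\log\frac1\eps+O(\eps),
\end{equation}
uniformly for $\beta$ in bounded subsets of $\R$.
\end{prop}

\subsubsection{Proof of Theorem \ref{thm:eigen} completed}

We have $R_0(i\beta_j)=1$ and
$$\frac{R_0'(i\beta_j)}{R_0(i\beta_j)}=\frac{2(2+\beta_j^2)}{1+\beta_j^2}>0.$$
By the Hurwitz theorem, there exist numbers $\zeta_\eps\to i\beta_j$ such that $R_\eps(\zeta_\eps)=1$. The derivatives of $R_\eps$ also converge near $i\beta_j$. Applying the mean value theorem on the horizontal segment from $i\Im\zeta_\eps$ to $\zeta_\eps$, we get
$$0=\log|R_\eps(\zeta_\eps)|=\log|R_\eps(i\Im\zeta_\eps)|+\Big(\frac{2(2+\beta_j^2)}{1+\beta_j^2}+o(1)\Big)\Re\zeta_\eps.$$
In view of \eqref{eq:modulus}, this gives
$$\Re\zeta_\eps\sim\frac{\beta_j^2}{2(2+\beta_j^2)}\,\eps\log\frac1\eps>0.$$
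By \eqref{eq:Dstar} and Proposition \ref{prop:evans}, the number $\eps\zeta_\eps/2$ is an eigenvalue of $\boL_c$ on $\boX^m$. It remains to set $\Lambda_j(c):=\sqrt3\,\zeta_\eps/(2c)$. \qed

\subsection{Instability in the original framework: Proof of Theorem \ref{thm:unstable}}

We choose $c_*$ so that $\Re\Lambda_1(c)>0$ for $c\geq c_*$, and we apply the classical construction of a solution on the unstable manifold. By Proposition \ref{prop:resolvent}, the operator $\boL_c$ has on $\boX^m$ an eigenvalue $\lambda$ with maximal real part $\gamma_0>0$. Let $W_\lambda$ be a corresponding eigenfunction. The Gearhart-Pr\"uss theorem gives $\|e^{\tau\boL_c}\|\leq Ce^{5\gamma_0\tau/4}$ for $\tau\geq0$.

In the variables $(\xi,\tau)$, the equation for $W:=(1-1/h-Z,w-Z)$ is $\partial_\tau W=\boL_cW+\boN(W)$. By Subsection \ref{sub:lag}, the map $\boN$ is smooth from a neighbourhood of $0$ in $\boX^m$ to $\boX^m$, and vanishes to second order at $0$. For $\tau_0$ sufficiently negative, the right-hand side of
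$$W(\tau)=\Re\big(e^{\lambda\tau}W_\lambda\big)+\int_{-\infty}^\tau e^{(\tau-\tau')\boL_c}\boN(W(\tau'))\,d\tau'$$
is therefore a contraction on the set of continuous functions such that
$$\sup_{\tau\leq\tau_0}e^{-\frac32\gamma_0\tau}\big\|W(\tau)-\Re(e^{\lambda\tau}W_\lambda)\big\|_{\boX^m}\leq1.$$
Its fixed point provides a solution to \eqref{LSGN} with $W(\tau)=O(e^{\gamma_0\tau})$.

We define the rescaled displacement of the particle $s$, with respect to its position in the solitary wave, as the integral of $w-Z$ from $-\infty$ to $\tau$ at fixed $s$. It is $O(e^{\gamma_0\tau})$ in $H^{m+1}(\R)$, and its derivative with respect to $s$ is $1/H-1/h$, as it should be. Returning to the variables $(x,t)$, we obtain a solution to \eqref{SGN}. Since $U_c$ is smooth, its distance to $U_c(\cdot-ct)$ in $\boX^m$ is $O(e^{\gamma t})$, with $\gamma:=\sqrt3\,c\gamma_0$.

Finally, the two components of $W_\lambda$ differ by a non-zero multiple of $e^{-\lambda\xi}X$. Hence there is a time at which $u-c(1-1/h)$ does not vanish identically. This quantity is zero for all the translates of $U_c$, so that the solution is then at a positive distance in $L^2(\R)^2$ from these translates. We bring this time to $t=0$ by a translation in time and space. \qed

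\numberwithin{equation}{section}

\section{Proofs of the virial identity and of the monotonicity formula}

In this section, $\lambda$ is purely imaginary, and we use the derivative $\dd:=H^2\,d/d\xi$. We set $r:=\rho(1+n/2)$, so that $1-r=T^2-n\rho/2$. By \eqref{eq:profile}, we have
\begin{equation}
\label{eq:dprofile}
\dd n=HnT,\qquad\dd Z=TZ,\qquad\dd T=-\frac{n\rho}2,\qquad\dd\rho=n\rho T,\qquad\dd r=nT\Big(r+\frac{\rho H}2\Big).
\end{equation}

\subsection{Proof of Lemma \ref{lem:virial}}

We first check that the quantities in \eqref{eq:reduced} solve the closed system
\begin{equation}
\label{eq:closed}
\begin{aligned}
\dd G&=\lambda H^2G+v-\eta,\\
\dd v&=\lambda H^2v+G-\Psi-T\eta+2nT(v-\eta),\\
\dd\eta&=G-\Psi-Tv,\\
\dd\Psi&=(\rho+2n)\eta-rv-2nT(G-\Psi).
\end{aligned}
\end{equation}
Indeed, \eqref{eq:dual} and \eqref{eq:reduced} give
$$\dd X=v+TX=\lambda H^2X+\eta+TX,\qquad\dd(H^2\phi)=G-\Psi+(1-r)X,$$
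as well as
$$\dd(H^2\psi)=\lambda H^4\psi+\dd(H^2\phi)+2nT(v-\eta).$$
The first three equations in \eqref{eq:closed} follow. Using \eqref{eq:ab}, we also have
$$\dd\Psi=(\rho+2n)(\eta+TX)-2nT\big(G-\Psi+(1-r)X\big)-(\dd r)X-r(v+TX),$$
and the coefficient of $X$ in this expression vanishes by \eqref{eq:dprofile}.

Since $\lambda\in i\R$, we deduce from \eqref{eq:closed} five identities in which $\lambda$ no longer appears:
\begin{equation}
\label{eq:five}
\begin{aligned}
\tfrac12\dd|G|^2&=\langle G,v\rangle-\langle G,\eta\rangle,\\
\tfrac12\dd|v|^2&=\langle G,v\rangle-\langle\Psi,v\rangle+2nT|v|^2-(1+2n)T\langle v,\eta\rangle,\\
\tfrac12\dd|\eta|^2&=\langle G,\eta\rangle-\langle\Psi,\eta\rangle-T\langle v,\eta\rangle,\\
\tfrac12\dd|\Psi|^2&=(\rho+2n)\langle\Psi,\eta\rangle-r\langle\Psi,v\rangle-2nT\langle G,\Psi\rangle+2nT|\Psi|^2,\\
\dd\langle G,v\rangle&=|v|^2-\langle v,\eta\rangle+|G|^2-\langle G,\Psi\rangle+2nT\langle G,v\rangle-(1+2n)T\langle G,\eta\rangle.
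\end{aligned}
\end{equation}

We next express the Wronskian in \eqref{eq:Pi}. Since $H^2\dot Z=ZT$ and $\dd(ZT)=(1-r)Z$, we have
$$\frac{\lambda\Pi}Z=\frac{T\,\dd(H^2\phi)-(1-r)H^2\phi}{H^2}=\frac{T(G-\Psi)-(1-r)\eta}{H^2}.$$
The first term in $I$ is thus $4\langle X/Z,\lambda\Pi\rangle$. We differentiate it using $\dd(X/Z)=v/Z$, $\dd\Pi=TZ(2X+G)$ and $\lambda H^2X=v-\eta$. This gives
\begin{align*}
H^2\dd\Big\langle\frac XZ,\lambda\Pi\Big\rangle&=\big\langle v,T(G-\Psi)-(1-r)\eta\big\rangle-T\langle v-\eta,G\rangle\\
&=T\langle G,\eta\rangle-T\langle\Psi,v\rangle-(1-r)\langle v,\eta\rangle.
\end{align*}
For the second term, \eqref{eq:dprofile} and \eqref{eq:five} give
\begin{align*}
H^2\dd\Big(\frac{T(|G|^2-|v|^2)}{2H^2}\Big)=&-\frac n4(1+3T^2)\big(|G|^2-|v|^2\big)-T\langle G,\eta\rangle+T\langle\Psi,v\rangle\\
&-2nT^2|v|^2+(1+2n)T^2\langle v,\eta\rangle.
\end{align*}
Lemma \ref{lem:virial} follows by adding these two identities. \qed

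\subsection{Proof of Proposition \ref{prop:mono}}

We write $\dot\boV=nH^{-4}\rho^{-3}\boQ$, and we split the proof into two steps.

\begin{step}
Computation of the quadratic form $\boQ$.
\end{step}

We have $\dd(H^{-2}\rho^{-3})=-5nTH^{-2}\rho^{-3}$. Hence, by Lemma \ref{lem:virial} and \eqref{eq:dprofile},
$$\boQ=\rho^3\Big((1+3T^2)\big(2\langle v,\eta\rangle-|G|^2\big)+(1-5T^2)|v|^2\Big)+\frac{2T}n\dd N-(1+9T^2)N+\dd K+T(1-4n)K.$$
It follows from \eqref{eq:five} that
$$\frac{\dd N}n=\rho T\big(5|v|^2-|\eta|^2-|G|^2-4\langle v,\eta\rangle\big)-4\langle\Psi,\eta\rangle+\rho\langle\Psi,v\rangle+4T\big(\langle G,\Psi\rangle-|\Psi|^2\big).$$
Computing $\dd K$ from \eqref{eq:five} as well, we find that the coefficients of $\boQ$ are exactly
$$\begin{array}{c|l}
|G|^2&1-\frac12T+\frac{15}2T^2-T^4-8T^6+3T^8+n\big(\frac34+2T+\frac{21}4T^2\big)\\[3pt]
|\Psi|^2&1-\frac14T+T^2+\frac52T^3-\frac52nT(1-T^2)\\[3pt]
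|v|^2&1-\frac1{20}T-2T^2-\frac32T^3+17T^4-16T^6+5T^8-\frac n2(1-3T)(1-T^2)\\[3pt]
|\eta|^2&1-T+\frac{11}2T^2-7T^4+n\big(\frac14+4T+\frac74T^2\big)\\[3pt]
\langle G,\Psi\rangle&-1+5T^2+n(T-10T^3)\\[3pt]
\langle G,v\rangle&-\frac{11}{10}-3T^2+3T^3-n(5T+3T^3)\\[3pt]
\langle G,\eta\rangle&-1+T-3T^3-n(2T+6T^3)\\[3pt]
\langle\Psi,v\rangle&\frac35-\frac52T^2-2T^3+5T^4+n\big(\frac14-\frac{11}4T^2+\frac52T^4\big)\\[3pt]
\langle\Psi,\eta\rangle&\frac32-7T+\frac{11}2T^2-5T^4-n(1-10T^2)\\[3pt]
\langle v,\eta\rangle&1+\frac{21}{10}T-12T^2+3T^3-4T^4+16T^6-6T^8+n\big(\frac15T-4T^2+6T^3\big).
\end{array}$$

\begin{step}
We have $\boQ\geq S/200$, where $S:=|G|^2+|\Psi|^2+|v|^2+|\eta|^2$.
\end{step}

For $c\leq\sqrt2$ and $\xi\leq0$, we have
$$0\leq T\leq\frac1{\sqrt2},\qquad0\leq n=c^2(1-T^2)-1\leq1-2T^2.$$
Since $\boQ$ is affine in $n$, it is enough to consider the two cases $n=0$ and $n=1-2T^2$. In each case, $\boQ=\sum_{l=0}^8T^l\boQ^{(l)}$ is a polynomial in $T$, which we expand in the Bernstein basis:
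$$\boQ=\sum_{i=0}^8\binom8i(\sqrt2T)^i(1-\sqrt2T)^{8-i}\,\boQ_i,\qquad\boQ_i:=\sum_{l=0}^i2^{-\frac l2}\binom il\binom8l^{-1}\boQ^{(l)}.$$
This is a convex combination of forms with constant coefficients, and the form $\boQ_8$ is the same in both cases. We are left with seventeen quadratic forms in four variables. Their coefficients, rounded to two decimals, are listed in Table \ref{table}.

\begin{table}[ht]
\centering\footnotesize
\setlength{\arraycolsep}{4pt}
$\begin{array}{c|rrrr|rrrrrr|rrr}
i&|G|^2&|\Psi|^2&|v|^2&|\eta|^2&\langle G,\Psi\rangle&\langle G,v\rangle&\langle G,\eta\rangle&\langle\Psi,v\rangle&\langle\Psi,\eta\rangle&\langle v,\eta\rangle&p_2&p_3&p_4\\\hline
0&1.00&1.00&1.00&1.00&-1.00&-1.10&-1.00&0.60&1.50&1.00&0.72&0.67&0.32\\
1&0.96&0.98&1.00&0.91&-1.00&-1.10&-0.91&0.60&0.88&1.19&0.69&0.66&0.45\\
2&1.05&0.97&0.96&0.92&-0.91&-1.15&-0.82&0.56&0.36&1.16&0.75&0.62&0.54\\
3&1.27&1.00&0.87&1.03&-0.73&-1.24&-0.75&0.45&-0.06&0.93&0.87&0.54&0.72\\
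4&1.62&1.08&0.79&1.21&-0.46&-1.35&-0.72&0.30&-0.40&0.52&1.03&0.48&1.02\\
5&2.10&1.23&0.83&1.42&-0.11&-1.45&-0.75&0.12&-0.70&-0.10&1.21&0.56&1.17\\
6&2.65&1.45&1.09&1.57&0.34&-1.52&-0.85&-0.05&-1.01&-0.86&1.42&0.85&0.97\\
7&3.13&1.77&1.51&1.57&0.88&-1.56&-1.04&-0.15&-1.39&-1.54&1.69&1.29&0.63\\
8&3.33&2.21&2.00&1.29&1.50&-1.54&-1.35&-0.11&-1.95&-1.83&2.02&1.79&0.21\\\hline
0&1.75&1.00&0.50&1.25&-1.00&-1.10&-1.00&0.85&0.50&1.00&0.84&0.22&0.64\\
1&1.88&0.76&0.63&1.52&-0.91&-1.54&-1.09&0.85&-0.12&1.20&0.63&0.20&0.29\\
2&2.22&0.53&0.75&1.90&-0.73&-2.04&-1.18&0.75&-0.42&1.12&0.45&0.16&0.39\\
3&2.73&0.39&0.82&2.36&-0.54&-2.52&-1.30&0.53&-0.42&0.81&0.34&0.16&1.67\\
4&3.34&0.39&0.86&2.79&-0.41&-2.94&-1.48&0.23&-0.19&0.33&0.36&0.19&2.42\\
5&3.96&0.58&0.97&3.09&-0.36&-3.20&-1.72&-0.07&0.08&-0.26&0.55&0.28&2.06\\
6&4.40&0.98&1.22&3.08&-0.27&-3.18&-1.93&-0.27&0.14&-0.92&0.96&0.59&1.75\\
7&4.33&1.55&1.58&2.56&0.17&-2.71&-1.93&-0.28&-0.39&-1.47&1.53&1.13&1.32
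\end{array}$
\caption{The forms $\boQ_i$ for $n=0$ (top) and for $n=1-2T^2$ (bottom).}
\label{table}
\end{table}

Let $\widetilde\boQ_i$ be the form with the rounded coefficients. Each coefficient is changed by at most $0.005$, so that $|\boQ_i-\widetilde\boQ_i|\leq0.0125\,S$. We complete the squares in $\widetilde\boQ_i-0.02\,S$, in the order $G$, $\Psi$, $v$, $\eta$. The first pivot is the first entry of the row minus $0.02$. The three other pivots $p_2$, $p_3$ and $p_4$ are given in the table up to $0.01$. All of them are positive. Hence $\boQ_i\geq0.0075\,S$ in each of the seventeen cases, which completes the proof of Proposition \ref{prop:mono}. \qed

\section{Proof of the asymptotics for large speeds}

This section is devoted to the proof of Proposition \ref{prop:large}. The number $\zeta$ remains in a bounded subset of $\C$, we have $\lambda=\eps\zeta/2$, and all the estimates are uniform in $\zeta$ as $\eps\to0$. We set $\ell:=\log(1/\eps)$, and we denote by $\xi_0<0$ the point where $H=2$. Since $R_\eps$ is unchanged when $f_\lambda$ is multiplied by a constant, we normalize $f_\lambda$ here by the condition $X\sim Ze^{(\lambda+\mu(\lambda)-k)(\xi-\xi_0)}$ at $-\infty$.

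\setcounter{step}{0}
\begin{step}
\label{S1}
At the point $\xi_0$, we have
\begin{equation}
\label{eq:initial}
(\sigma,\Pi,X,Y)=(1,Z^2,Z,Z)+\lambda F_\eps+O(|\lambda|^2),
\end{equation}
where $F_\eps$ is a real vector, which is bounded as $\eps\to0$.
\end{step}

On $(-\infty,0]$, the function $H(\xi_0+\cdot)$ solves $\dot H=(1-1/H)\sqrt{1-\eps H}$ with final value $2$. It depends continuously on $\eps\in[0,1/4]$, and it converges to $1$ at a uniform exponential rate. The same holds for the coefficients of \eqref{eq:dual} and their limits. For $\lambda=\eps=0$, the roots of \eqref{eq:disp} are $1$, $0$, $0$ and $-1$, so that the largest one is simple. By the result recalled in Subsection \ref{sub:evans}, the solution $f_\lambda(\xi_0+\cdot)$ is analytic in $\lambda$ on a fixed disc around $0$, with bounds which are uniform for small $\eps$. It is real when $\lambda$ is real, and it is the translation mode when $\lambda=0$. The Taylor formula gives \eqref{eq:initial}. It also follows that $X_*$, $Y_*$, $\sigma_*$ and $\Pi_*$ are analytic in $\zeta$.

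\medskip

On the interval $[\xi_0,0)$, we use the variable $\theta:=1-T$, and we denote by a prime the corresponding derivative. It ranges over $[\theta_0,1)$, where $\theta_0=1-T_0\in[\eps,2\eps]$ and $T_0:=\sqrt{1-2\eps}$. By \eqref{eq:profile}, the system \eqref{eq:sigma} becomes
\begin{equation}
\label{eq:theta}
\sigma'=\frac{\zeta\Pi}{Z^3T^2},\qquad\Pi'=Z'(X+Y),\qquad X'=\frac{\zeta X}Z+Z'\sigma,\qquad Y'=\frac{\zeta(X+Y)}Z+Z'\sigma,
\end{equation}
where
\begin{equation}
\label{eq:Z}
Z=1-\frac\eps{1-T^2}\geq\frac12,\qquad1-Z\leq\frac\eps\theta,\qquad0\leq Z'=\frac{2\eps T}{(1-T^2)^2}\leq\frac{2\eps T}{\theta^2}.
\end{equation}
We will use twice the following remark. If a function $g$ satisfies $|g'|\leq\delta T$ for $T\leq1/2$, and $\int_0^{T_0}|g|\,dT\leq\delta$, then $g_*=O(\delta)$, and
\begin{equation}
\label{eq:fp}
\fp\int_0^{T_0}\frac g{T^2}\,dT=-\frac{g_*}{T_0}+\int_0^{T_0}\frac{g-g_*}{T^2}\,dT=O(\delta).
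\end{equation}

\begin{step}
\label{S2}
For $\theta_0\leq\theta<1$, we have
\begin{equation}
\label{eq:first}
T|\sigma-1|+|\Pi-Z^2|+|X-Z|+|Y-Z|=O(\theta).
\end{equation}
Moreover,
\begin{equation}
\label{eq:limits}
(\sigma_*,\Pi_*,X_*,Y_*)=\big(1-\zeta,\ 1,\ e^\zeta,\ (1+\zeta)e^\zeta\big)+O(\eps\ell).
\end{equation}
\end{step}

Let $\Gamma(\theta)$ be the maximum of $1+|\Pi|+|X|+|Y|$ on $[\theta_0,\theta]$. The first equation in \eqref{eq:theta} gives $T|\sigma|\leq C\Gamma$. The other ones then give
$$\Gamma(\theta)\leq C+C\int_{\theta_0}^\theta\Big(1+\frac{Z'}T\Big)\Gamma.$$
The integral of $Z'/T$ is at most $2$ by \eqref{eq:Z}, so that $\Gamma$ is bounded by the Gronwall lemma. Integrating the first equation again, we get $\sigma-1=O(\theta/T)$, and therefore $Z'(\sigma-1)=O(\eps/\theta)$. In particular, $(X-Z)'$ and $(Y-Z)'$ are bounded, which gives the estimates for $X$ and $Y$ in \eqref{eq:first}. Next,
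\begin{equation}
\label{eq:dPi}
(\Pi-Z^2)'=Z'(X+Y-2Z)=O\Big(\frac{\eps T}\theta\Big).
\end{equation}
This completes the proof of \eqref{eq:first}, and also shows that $\Pi-Z^2=O(\eps\ell)$.

By \eqref{eq:Z} and \eqref{eq:first}, the functions $X_1:=1+X-Z$ and $Y_1:=1+Y-Z$ are equal to $X/Z$ and $Y/Z$ up to $O(\eps)$. Hence
$$X_1'=\zeta X_1+O\Big(\frac\eps\theta\Big),\qquad Y_1'=\zeta(X_1+Y_1)+O\Big(\frac\eps\theta\Big),$$
with initial values $1+O(\eps)$. It follows that $X_1=e^{\zeta\theta}+O(\eps\ell)$ and $Y_1=(1+\zeta\theta)e^{\zeta\theta}+O(\eps\ell)$. Since $Z_*=1-\eps$, we obtain the last three components of \eqref{eq:limits}. Finally, by \eqref{eq:Z} and \eqref{eq:dPi}, we can apply \eqref{eq:fp} to $g=\Pi/Z^3-1$ with $\delta=O(\eps\ell)$. This gives
$$\sigma_*=\sigma(\xi_0)+\zeta\,\fp\int_0^{T_0}\frac{1+g}{T^2}\,dT=1-\zeta+O(\eps\ell).$$
This proves \eqref{eq:limits}, and with it the first assertion of Proposition \ref{prop:large}.

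\medskip

The error in \eqref{eq:limits} has the size of the effect we are looking for. In order to go further, we restrict to $\zeta=i\beta$, with $\beta\in\R$, and we rely on \eqref{eq:singular}.

\begin{step}
\label{S3}
For $\zeta=i\beta$, we have
\begin{equation}
\label{eq:second}
|X|^2-Z^2=O(\eps),\quad|\Pi|^2-Z^4=O(\eps),\quad\big(|\Pi|^2-Z^4\big)'=O(\eps T),\quad\int_{\theta_0}^1Z'\,|\Im(\bar\sigma X)|=O(\eps).
\end{equation}
\end{step}

By \eqref{eq:first}, the imaginary parts of $T\sigma$, $\Pi$, $X$ and $Y$ are $O(\theta)$. By Step \ref{S1}, the real parts of $\sigma-1$, $\Pi-Z^2$, $X-Z$ and $Y-Z$ are $O(\eps^2)$ at $\theta_0$. We take real parts in \eqref{eq:theta}. We first get $\Re\sigma'=O(\theta/T^2)$, so that $\Re\sigma=1+O(\theta^2/T)$. Then $(\Re X-Z)'$ and $(\Re Y-Z)'$ are $O(\theta)$, and so is $(\Re\Pi-Z^2)'$. These three differences are therefore $O(\theta^2)$, and we are led to
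$$\langle\sigma,X\rangle=Z+O\Big(\frac{\theta^2}T\Big),\qquad\langle\Pi,X\rangle=Z^3+O(\theta^2),\qquad\langle\Pi,Y\rangle=Z^3+O(\theta^2).$$
In view of \eqref{eq:theta} and \eqref{eq:Z}, it follows that
\begin{gather*}
\big(|X|^2-Z^2\big)'=2Z'\big(\langle\sigma,X\rangle-Z\big)=O(\eps),\\
\big(|\Pi|^2-Z^4\big)'=2Z'\big(\langle\Pi,X+Y\rangle-2Z^3\big)=O(\eps T).
\end{gather*}
This gives the first three estimates in \eqref{eq:second}. For the last one, we compute
$$\big(\Im(\bar\sigma X)\big)'=\beta\Big(\frac{\langle\sigma,X\rangle}Z-\frac{\langle\Pi,X\rangle}{Z^3T^2}\Big)=\beta\Big(1-\frac1{T^2}\Big)+O\Big(\frac{\theta^2}{T^2}\Big)=O\Big(\frac\theta{T^2}\Big).$$
Hence $\Im(\bar\sigma X)=O(\eps+\theta^2/T)$. We conclude using $\int Z'\leq1$ and $Z'\theta^2/T\leq2\eps$.

\begin{step}
End of the proof.
\end{step}

The function $\bar XY-\bar\sigma\Pi$ tends to $0$ at $-\infty$, and by \eqref{eq:singular} its derivative is purely imaginary. We can thus write it as $iJ$, with $J$ real. We have $J(\xi_0)=O(\eps)$ by Step \ref{S1}, and
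$$J'=\beta\Big(\frac{|X|^2}Z+\frac{|\Pi|^2}{Z^3T^2}\Big)-2Z'\,\Im(\bar\sigma X).$$
We integrate this identity using \eqref{eq:second}, and we apply \eqref{eq:fp} to $g=(|\Pi|^2-Z^4)/Z^3$ with $\delta=O(\eps)$. We obtain
$$J_*=\beta\,\fp\int_0^{T_0}Z\Big(1+\frac1{T^2}\Big)\,dT+O(\eps).$$
The remaining integral is explicit. By \eqref{eq:Z}, it is equal to
$$\fp\int_0^{T_0}\Big(1+\frac{1-\eps}{T^2}-\frac{2\eps}{1-T^2}\Big)\,dT=-\frac\eps{T_0}-\eps\log\frac{1+T_0}{1-T_0}=-\eps\ell+O(\eps).$$
Therefore,
$$\bar X_*Y_*-\bar\sigma_*\Pi_*=iJ_*,\qquad\text{with}\qquad J_*=-\beta\eps\ell+O(\eps).$$
In particular, the numbers $\bar X_*Y_*$ and $\bar\sigma_*\Pi_*$ have the same real part. By \eqref{eq:limits}, both are equal to $1+i\beta+O(\eps\ell)$. As a consequence,
$$|R_\eps(i\beta)|^2-1=\frac{J_*\,\Im\big(\bar X_*Y_*+\bar\sigma_*\Pi_*\big)}{|\sigma_*\Pi_*|^2}=-\frac{2\beta^2}{1+\beta^2}\,\eps\ell+O(\eps).$$
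This gives \eqref{eq:modulus}, and completes the proof of Proposition \ref{prop:large}. \qed

\appendix

\section{Complements on the operator $\boL_c$ and the function $D_c$}

\subsection{The exponents at infinity}
\label{sub:roots}

For $\mu=i\kappa\in i\R$, equation \eqref{eq:disp} means that
$$\lambda=-i\Big(\kappa\pm\frac{\sqrt\eps\,\kappa}{\sqrt{1+\kappa^2}}\Big).$$
Hence there is no imaginary root when $\Re\lambda>0$. For large positive $\lambda$, two roots are close to $\pm1$, and the other two are at a bounded distance from $-\lambda$. By continuity, one root has a positive real part, and three have negative real parts, whenever $\Re\lambda>0$.

The two functions of $\kappa$ in the parenthesis are increasing diffeomorphisms of $\R$, which only agree at $0$. For $\lambda\in i\R\setminus\{0\}$, there are thus exactly two imaginary roots, and they are simple. The other two are exchanged by the map $\mu\mapsto-\bar\mu$. For $\lambda=0$, the roots are $0$, $0$ and $\pm k$.

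In all cases, there is a unique root $\mu(\lambda)$ with positive real part, and it is simple. By the Rouch\'e theorem, $\mu(\lambda)\to1$ as $|\lambda|\to+\infty$. We can therefore choose $\alpha_c$, locally uniformly in $c$, such that
\begin{equation}
\label{eq:alpha}
0<\alpha_c<\min\Big\{c^{-4},\ \inf_{\Re\lambda\geq0}\Re\mu(\lambda)\Big\}.
\end{equation}

\subsection{Proof of Proposition \ref{prop:resolvent}}

We set $H^m_\alpha:=e^{\alpha\xi}H^m(\R)$. Since $\alpha^2<c^{-8}=\min(1/b)$, the operator $1/b-\partial_{\xi\xi}$ is an isomorphism from $H^{m+2}_\alpha$ onto $H^m_\alpha$ by the Lax-Milgram theorem. Hence $\boL_c$ is a bounded perturbation of $-\partial_\xi$, and it generates a group.

We take as a new unknown $\chi:=\dot\psi+\psi$, which identifies $\boX^m_\alpha$ with $(H^m_\alpha)^2$. Since $b\ddot q=q-a\phi-\dot b\dot\psi$, the operator $\boL_c$ becomes $\boL_0+\boK$, where
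$$\boL_0:=-\partial_\xi+B_0,\qquad B_0:=\begin{pmatrix}0&1\\-a/b&-\dot b/b\end{pmatrix},\qquad\boK(\phi,\chi):=\Big(-\psi,\ \dot q+\frac{q+\dot b\psi}b\Big).$$
The operator $\boK$ is bounded from $(H^m_\alpha)^2$ to $(H^{m+1}_\alpha)^2$. The matrix $B_0$ converges exponentially at infinity to a matrix with eigenvalues $\pm i\sqrt\eps$. A fundamental matrix $F$ of $\dot F=B_0F$ is therefore bounded, as well as its inverse and all their derivatives. Since $\boL_0=-F\partial_\xi F^{-1}$, we have
$$\big\|(\lambda-\boL_0)^{-1}\big\|\leq\frac C{\alpha+\delta},$$
for $\Re\lambda\geq\delta$. It follows that
$$(\lambda-\boL_0)^{-1}\boK=\frac1\lambda\Big(\boK+(\lambda-\boL_0)^{-1}\boL_0\boK\Big)=O\Big(\frac1{|\lambda|}\Big).$$
A Neumann series provides the bound for the resolvent of $\boL_c$ outside a disc, with constants which are locally uniform in $c$.

Let $\boL_\infty$ be the operator obtained by replacing $(a,b)$ by $(\eps,1)$. The determinant of the symbol of $\lambda-\boL_\infty$ vanishes only when \eqref{eq:disp} has a root with real part $\alpha$. By Subsection \ref{sub:roots}, the half-plane $\Re\lambda\geq\delta$ is thus contained in the resolvent set of $\boL_\infty$. The difference $\boL_c-\boL_\infty$ is compact from $\boX^{m+1}_\alpha$ to $\boX^m_\alpha$, and the conclusion follows from the analytic Fredholm theorem. \qed

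\subsection{Proof of Proposition \ref{prop:evans}}
\label{sub:evans}

We use a standard fact (see \cite[Section 1]{PW1}). Consider a linear differential system whose matrix depends analytically on $\lambda$, and converges exponentially at $-\infty$, locally uniformly in $\lambda$. Assume that the limit has a simple eigenvalue $\nu$, whose real part is larger than those of the other eigenvalues, and fix an analytic eigenvector. Then there is a unique solution asymptotic to $e^{\nu\xi}$ times this eigenvector. It is given by a Volterra equation, so that it is analytic in $\lambda$, and continuous with respect to additional parameters.

We apply this fact to \eqref{eq:dual}, with $\nu=\lambda+\mu(\lambda)$, and with the eigenvector $(1,\nu/\mu,\mu,\eps\mu/\nu)$ multiplied by the limit of $Ze^{-k\xi}$ at $-\infty$. This defines $f_\lambda$, and gives the regularity of $D_c$. The solution $f_0$ is the translation mode.

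Concerning $(i)$, we deduce from \eqref{eq:sigma} that
$$\frac d{d\xi}(XY-\sigma\Pi)=\lambda\Big(X^2+2XY-\frac{\Pi^2}{Z^2T^2}\Big).$$
We integrate from $-\infty$ to $0$. For $\lambda=0$, we have $X=Y=Z$ and $\Pi=Z^2$. Hence, by \eqref{eq:Dstar} and \eqref{eq:profile},
$$\lim_{\lambda\to0}\frac{D_c(\lambda)}{\lambda^2}=\frac2\eps\,\fp\int_0^kZ\Big(3-\frac1{T^2}\Big)\,dT=\frac4\eps\big(2k-\eps\artanh k\big).$$
This number is positive, since $(1-k^2)\artanh k<k$.

We turn to $(ii)$. Let $\lambda\neq0$, with $\Re\lambda\geq0$. Given an eigenfunction of $\boL_c$, the functions $X=(\psi-\phi)/\lambda$ and $Y=(q-\psi)/\lambda$ are potentials for the corresponding solution to \eqref{eq:lin}. The eigenfunctions therefore correspond to the solutions $f$ to \eqref{eq:dual} such that $e^{-(\lambda+\alpha)\xi}f\in L^2(\R)$. By Subsection \ref{sub:roots}, this condition holds at $-\infty$ if and only if $f$ is a multiple of $f_\lambda$.

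Let $\mathcal S$ be the space of the solutions such that $e^{-\lambda\xi}f$ is bounded at $+\infty$. It has dimension three. For $f\in\mathcal S$, the function $e^{-\lambda\xi}f$ decays exponentially if $\Re\lambda>0$. For $f\notin\mathcal S$, it grows like $e^{\mu(\lambda)\xi}$. In view of \eqref{eq:alpha}, it remains to prove that $f_\lambda\in\mathcal S$ if and only if $D_c(\lambda)=0$.

Given two solutions $f_1$ and $f_2$ to \eqref{eq:dual}, we set
$$\mathcal B(f_1,f_2):=\psi_1(\xi)Y_2(-\xi)+Y_1(\xi)\psi_2(-\xi)-\phi_1(\xi)\Phi_2(-\xi)-\Phi_1(\xi)\phi_2(-\xi).$$
Since $a$ and $b$ are even, a differentiation shows that this quantity does not depend on $\xi$. For $\lambda\neq0$, the values of $(\psi,Y,\phi,\Phi)$ at $0$ are coordinates on the space of solutions, so that the bilinear form $\mathcal B$ is non-degenerate. Letting $\xi\to+\infty$, we see that $\mathcal B(f,f_\lambda)=0$ for any $f\in\mathcal S$. Hence $\mathcal S$ is exactly the kernel of $\mathcal B(\cdot,f_\lambda)$. Since $\mathcal B(f_\lambda,f_\lambda)=2D_c(\lambda)$, the proof of Proposition \ref{prop:evans} is complete. \qed

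\end{document}
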